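\documentclass[12pt]{amsart}
\usepackage{amsmath, amssymb, amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{hild}{Hildebrand's Theorem}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\CT}{\mathcal{T}}

\begin{document}

\title{The least proportion of cubic residues}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For $m\ge 2$, let $\gamma_m$ be the asymptotically least possible proportion of the integers up to $x$ that are $m$-th power residues modulo a prime. Granville and Soundararajan \cite{GS} determined $\gamma_2$, confirming a conjecture of Hall and Montgomery, and left the value of $\gamma_m$ open for every $m\ge 3$. We settle the cubic case by showing that
\[
\gamma_3=1+\frac{\pi^2}{12}+\operatorname{Li}_2(-e)=0.01618\ldots.
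\]
\end{abstract}

\maketitle

\section{Introduction}

Let $m\ge 2$ be an integer and let $\ell$ be a prime. We ask how small
\[
N_m(x;\ell):=|\{n\le x\colon n\equiv a^m \!\!\pmod{\ell}\text{ for some }a\}|
\]
can be. For large $\ell\equiv 1\pmod m$ one expects about $x/m$. However, if $\ell$ may be arbitrarily large in terms of $x$, then the values of a character of order $m$ can be prescribed at all primes up to $x$, and multiplicativity is the only remaining constraint. The worst case is measured by
\[
\gamma_m:=\liminf_{x\to\infty}\ \inf_{\ell}\frac{N_m(x;\ell)}{x}.
\]

Heath-Brown conjectured that $\gamma_2>0$, and this was proved by Hall \cite{Hall96}. Hall and Montgomery independently conjectured that the extremal case is the one where the prime non-residues are the primes above $x^{1/(1+\sqrt e)}$. Granville and Soundararajan \cite{GS} confirmed this, obtaining $\gamma_2=0.1715\ldots$. For $m\ge3$ they showed in \cite[Theorem 2]{GS} that
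\[
0<\gamma_m\le\rho(m),
\]
where $\rho$ is the Dickman function, and they pointed out that the exact value is not known for any such $m$. For cubes this gives $0<\gamma_3\le 0.0486\ldots$, and we know of no later improvement. In this paper we determine $\gamma_3$. Put
\[
\kappa:=1-\log(1+e)+\int_1^e\frac{\log t}{1+t}\,dt
=1+\frac{\pi^2}{12}+\operatorname{Li}_2(-e)=0.01618\ldots.
\]

\begin{theorem}\label{th:main}
Uniformly over completely multiplicative functions $f$ whose values are cube roots of unity, one has
\[
|\{n\le x\colon f(n)=1\}|\ge(\kappa+o(1))x
\]
as $x\to\infty$. The constant is best possible, and $\gamma_3=\kappa$.
\end{theorem}

Equivalently, the real part of the mean value of such a function is at least $(3\kappa-1)/2+o(1)=-0.4757\ldots+o(1)$. Equality holds when $f(p)=1$ for $p\le x^{1/(1+e)}$ and $f(p)=e^{2\pi i/3}$ for all larger $p$. Our argument does not treat $m\ge4$.

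We will deduce Theorem \ref{th:main} from a continuous statement. For $v>0$, break off a piece of uniformly distributed length from a stick of length $v$, and repeat indefinitely with what is left. Let $\Pi_v$ be the collection of lengths obtained, which we call \emph{parts}. This is the Poisson--Dirichlet partition of $v$, the usual model for the logarithms of the prime factors of an integer of size $e^v$ (see \cite{ABT}). By a \emph{labelling} we mean a step function $a\colon(0,\infty)\to\Z/3\Z$ which has finitely many steps and vanishes near $0$. Write
\[
p_j(v):=\PP\Bigl(\sum_{T\in\Pi_v}a(T)=j\Bigr)\qquad(j\in\Z/3\Z).
\]

\begin{theorem}\label{th:cont}
For every labelling and every $v>0$ one has $p_0(v)\ge\kappa$.
\end{theorem}

The proof relies on the following sharp sieve bound of Hildebrand \cite{Hil} (see also \cite[Lemma 2.1]{GS}).

\begin{hild}
Fix $\theta>0$. If $\mathcal P$ is a set of primes $\le x$ with $\prod_{p\in\mathcal P}(1-1/p)=e^{-\theta}+o(1)$, then at least $(\rho(e^\theta)+o(1))x$ integers up to $x$ have no prime factor in $\mathcal P$.
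\end{hild}

Our starting point is that of \cite[Section 5]{GS}. An integral equation, which goes back to Wirsing \cite{Wir}, allows one to work with an average over a bounded range of $v$, and this range is located by the logarithmic measure of the support of $a$. For us the quantity to be averaged is $\min_jp_j(v)$, and the new difficulty is that there are two non-zero labels. We use the fact that the subset sums of any two non-zero elements cover $\Z/3\Z$. Each pair of parts is given a weight depending on $v$, in such a way that every residue class can pay for all the weights. We then compare the weights, pair by pair, with those in the extremal example.

\section{Two reductions}\label{sec:red}

Throughout the paper $y_+=\max(y,0)$ and
\[
u=e+1,\qquad c=e-1,\qquad \lambda=\log c=0.54132\ldots.
\]
For $2\le v\le u$ let
\[
I(v)=\iint_{\substack{1\le t<t'\\ t+t'\le v}}\frac{dt\,dt'}{tt'}=\int_2^v\frac{\log(w-1)}{w}\,dw,
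\qquad R(v)=1-\log v+I(v).
\]
Then $vR'(v)=\log(v-1)-1$, so $R$ decreases to $R(u)=\kappa$. Recall that $\rho(v)=1-\log v$ on $[1,2]$, and that $v\rho'(v)=-\rho(v-1)$ and $v\rho(v)=\int_{v-1}^v\rho$ for $v>1$. Thus $\rho=R$ on $[2,3]$ and $\rho\le R$ on $[3,u]$. We also have
\begin{equation}\label{eq:Rid}
vR(v)=\int_2^eI+\int_e^vR+\int_{v-1}^e(1-\log w)\,dw\qquad(e\le v\le u).
\end{equation}
Indeed, the two sides have the same derivative. They agree at $v=e$ because $eI(e)=\int_2^eI+\int_1^c\log w\,dw$ and $\int_1^e\log w\,dw=1=e-c$.

We need one standard property of $\Pi_v$ (see \cite{ABT}): a part chosen with probability proportional to its length is uniform on $(0,v)$, and given that it equals $t$, the other parts are distributed as $\Pi_{v-t}$. In other words, for non-negative measurable $\Phi$,
\begin{equation}\label{eq:palm}
\E\sum_{T\in\Pi_v}\Phi(T,\Pi_v\setminus\{T\})=\int_0^v\E\,\Phi(t,\Pi_{v-t})\,\frac{dt}{t}.
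\end{equation}
Iteration gives the corresponding formula for sums over $k$ distinct parts. Since the parts add up to $v$, \eqref{eq:palm} also gives
\begin{equation}\label{eq:inteq}
vp_j(v)=\int_0^vp_{j-a(t)}(v-t)\,dt.
\end{equation}

\subsection{Deduction of Theorem \ref{th:main} from Theorem \ref{th:cont}}
The passage from integers to a continuous model is carried out in general in \cite[Section 4]{GS}. In our case there is a short direct argument.

\begin{proof}[Proof that Theorem \ref{th:cont} implies Theorem \ref{th:main}]
Let $\zeta=e^{2\pi i/3}$. The proportion of $n\le x$ with $f(n)=1$ is $\frac13+\frac23\operatorname{Re}\sigma+o(1)$, where $\sigma=x^{-1}\sum_{n\le x}f(n)$. Suppose that this proportion tends to a limit smaller than $\kappa$ along some sequence of pairs $(f,x)$ with $x\to\infty$. Hall's form of Hal\'asz's theorem (\cite{Hall95}, see \cite[Lemma $1'$]{GS}) gives
\[
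\sigma\ll\exp\Bigl(-\eta\sum_{p\le x}\frac{1-\operatorname{Re}f(p)}{p}\Bigr)
\]
for such $f$, with an absolute constant $\eta>0$. Let $q$ run over prime powers and put $w(p^j)=1/(jp^j)$. As $\kappa<1/3$, the mean $\sigma$ stays away from $0$, and so along our sequence
\begin{equation}\label{eq:bounded}
\sum_{\substack{q\le x\\ f(q)\ne1}}w(q)\le C
\end{equation}
for some constant $C$.

Write $f=1*g$. Then $\sum_d g(d)d^{-1-s}=\exp(\sum_qw(q)(f(q)-1)q^{-s})$, and hence
\begin{equation}\label{eq:series}
\sigma=\sum_{k\ge0}\frac1{k!}\sum_{q_1,\dots,q_k\le x}\psi(q_1,\dots,q_k)\prod_{i=1}^kw(q_i)(f(q_i)-1),
\end{equation}
where $\psi=\lfloor y\rfloor/y$ with $y=x/(q_1\cdots q_k)$.

Let $P(z)=\exp(\sum_{q\le z}w(q)-\gamma)$, where $\gamma$ is Euler's constant, and let $J_q=(P(q-1),P(q)]$. Then $\int_{J_q}dt/t=w(q)$, and by Mertens' theorem $t=\log q+O(1)$ for $t\in J_q$. Define a labelling by $\zeta^{a(t)}=f(q)$ for $t\in J_q$ with $q\le x$, and $a(t)=0$ elsewhere. Expanding the product and using \eqref{eq:palm}, we see that
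\[
\sigma':=\E\prod_{T\in\Pi_{\log x}}\bigl(1+(\zeta^{a(T)}-1)\bigr)
\]
is also given by \eqref{eq:series}, with $\psi$ replaced by the proportion $\psi'$ of $J_{q_1}\times\dots\times J_{q_k}$ on which $t_1+\dots+t_k\le\log x$. Here the proportion is taken for the measure $\prod_i dt_i/t_i$.

Fix $k\ge1$. If $|\log y|>\sqrt{\log x}$, then $\psi-\psi'=o(1)$. Otherwise the largest $q_i$ exceeds $x^{1/(2k)}$ and, given the others, its logarithm lies in an interval of length $2\sqrt{\log x}$. By \eqref{eq:bounded} and Mertens' theorem such tuples contribute $o(1)$. The $k$-th terms of both series are at most $(2C)^k/k!$ in modulus, so $\sigma-\sigma'\to0$. But $\frac13+\frac23\operatorname{Re}\sigma'=p_0(\log x)\ge\kappa$ by Theorem \ref{th:cont}, a contradiction. This proves the lower bound.

If $\ell\not\equiv1\pmod3$, every integer is a cube modulo $\ell$. Otherwise let $f(\ell)=1$ and let $f$ agree with a cubic character modulo $\ell$ at all other primes. Every $n$ with $f(n)=1$ is then a cube modulo $\ell$. Hence $\gamma_3\ge\kappa$.

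For the converse take $f(p)=1$ for $p\le x^{1/u}$ and $f(p)=\zeta$ otherwise. As $u<4$, an integer $n\le x$ has $k\le3$ prime factors exceeding $x^{1/u}$, counted with multiplicity. The indicator of $f(n)=1$ is therefore $1-k+\binom k2$. By Mertens' theorem its mean is $1-\log u+I(u)+o(1)=\kappa+o(1)$. By Chebotarev's theorem there are primes $\ell>x$ with a cubic character that agrees with $f$ up to $x$ (see \cite[Section 2a]{GS}). Hence $\gamma_3\le\kappa$.
\end{proof}

\subsection{Reduction of Theorem \ref{th:cont} to the construction of a minorant}\label{ssec:norm}
Fix a labelling, and put
\[
F(v)=\int_{\substack{0<t\le v\\ a(t)\ne0}}\frac{dt}{t}.
\]
The value of $p_0(V)$ is unchanged if we set $a=1$ on $(V,\infty)$, and also if we rescale $t$ and $V$ by the same factor. So it is enough to prove Theorem \ref{th:cont} for labellings with
\begin{equation}\label{eq:norm}
F(c)=\lambda,
\end{equation}
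which we assume from now on. Then $F(v)\le\log v$ for $v\ge c$. The extremal labelling, which is $0$ on $(0,1]$ and $1$ on $(1,\infty)$, satisfies \eqref{eq:norm}.

For $0<\alpha\le\lambda$ let $t_\alpha$ be the least $t$ with $F(t)=\alpha$. The map $\alpha\mapsto t_\alpha$ carries Lebesgue measure to the measure $dt/t$ on $\{t\le c\colon a(t)\ne0\}$. Moreover
\begin{equation}\label{eq:quant}
t_\beta\ge e^{\beta-\alpha}t_\alpha\quad(\alpha\le\beta),\qquad\text{and so}\qquad t_\alpha\le e^\alpha.
\end{equation}
Define
\[
s(v)=\begin{cases}0&\text{if }v<0,\\ 1-F(v)&\text{if }0\le v\le c,\\ \rho(v)&\text{if }v>c.\end{cases}
\]
On $[0,\infty)$ this function is continuous and non-increasing, and $s(v)\ge\rho(\max(v,c))$. Let $N_v$ be the number of parts of $\Pi_v$ with non-zero label, so that $\E N_v=F(v)$.

\begin{lemma}\label{le:s}
For every $v>0$ one has $\PP(N_v=0)\ge s(v)$.
\end{lemma}

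\begin{proof}
For $v\le c$ this is Markov's inequality. For $v>c$, let $\mathcal P$ consist of the primes $p\le x$ with $a(v\log p/\log x)\ne0$. An integer up to $x$ has boundedly many prime factors in $\mathcal P$. By inclusion-exclusion, Mertens' theorem and \eqref{eq:palm}, the proportion having none tends to $\PP(N_v=0)$ as $x\to\infty$. Hildebrand's theorem now gives $\PP(N_v=0)\ge\rho(e^{F(v)})\ge\rho(v)$.
\end{proof}

Let $H(v)=\min\{1-\log2,\ (1-\log v)_+\}$, a non-increasing function.

\begin{proposition}\label{prop:L}
Assume \eqref{eq:norm}. There is a bounded measurable function $L$ on $(0,u]$ such that
\begin{itemize}
\item[(a)] $L\le p_1$ and $L\le p_2$ on $(0,u]$;
\item[(b)] $L+H\le p_0$ on $(0,e]$;
\item[(c)] $L\le R$ on $(e,u]$;
\item[(d)] $\int_0^uL\ge\int_2^eI+\int_e^uR$.
\end{itemize}
\end{proposition}

By \eqref{eq:Rid}, the right side of (d) equals $u\kappa$.

\begin{proof}[Proof of Theorem \ref{th:cont} assuming Proposition \ref{prop:L}]
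For $v\le3$, Lemma \ref{le:s} gives $p_0(v)\ge s(v)\ge\rho(3)>\kappa$. It also gives $p_0\ge R$ on $[e,3]$. Let $d=(R-p_0)_+$ on $[3,u]$ and $d=0$ on $(0,3)$. By (a)--(c), on all of $(0,u]$ we have
\begin{equation}\label{eq:three}
p_1\ge L-d,\qquad p_2\ge L-d,\qquad p_0\ge L-d+H.
\end{equation}

Let $3\le v\le u$. By \eqref{eq:inteq} and \eqref{eq:three},
\begin{equation}\label{eq:p0}
vp_0(v)\ge\int_0^v(L-d)+\int_{\substack{0<t\le c\\ a(t)=0}}H(v-t)\,dt.
\end{equation}
The function $tH(v-t)$ is non-decreasing in $t$, so \eqref{eq:quant} gives
\[
\int_{\substack{0<t\le c\\ a(t)\ne0}}H(v-t)\,dt=\int_0^\lambda t_\alpha H(v-t_\alpha)\,d\alpha
\le\int_1^cH(v-t)\,dt.
\]
The last integral in \eqref{eq:p0} is therefore at least
\[
\int_0^1H(v-t)\,dt=\int_{v-1}^e(1-\log w)\,dw.
\]
Also $\int_0^vL\ge\int_2^eI+\int_e^vR$ by (c) and (d). Comparing with \eqref{eq:Rid}, we obtain $vp_0(v)\ge vR(v)-\int_3^vd$. Thus $3\sup d\le(u-3)\sup d$, which forces $d=0$. In particular $p_0\ge R\ge\kappa$ on $[3,u]$.

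Finally let $\mu=\min(p_0,p_1,p_2)$ and $M(v)=v^{-1}\int_0^v\mu$. By \eqref{eq:three} and (d) we have $M(u)\ge\kappa$. By \eqref{eq:inteq} we have $\mu\ge M$, so $M'(v)=(\mu(v)-M(v))/v\ge0$ almost everywhere. Hence $p_0(v)\ge M(v)\ge\kappa$ for all $v\ge u$.
\end{proof}

\section{Proving Proposition \ref{prop:L}: the weights}\label{sec:weights}

In this section we define $L$, verify (a)--(c), and deduce (d) from an estimate for a single pair of parts. That estimate is proved in Sections \ref{sec:num}--\ref{sec:pair}.

\subsection{Definition of the minorant}
A \emph{pair} is a point of the triangle $\CT=\{(\alpha,\beta)\colon0<\alpha<\beta\le\lambda\}$, and integrals over pairs are taken with respect to area. Ignoring a null set, we call a pair \emph{pure} if $a(t_\alpha)=a(t_\beta)\ne0$, and \emph{mixed} if its two labels are $1$ and $2$. Write
\[
S=t_\alpha+t_\beta,\qquad S^*=e^\alpha+e^\beta,
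\]
so that $S\le S^*<u$. Let $K(v)$ be the area of the set of pairs with $S^*\le v$. Then $K=I$ on $[2,e]$. Define
\[
\phi(v)=\begin{cases}1&\text{if }0\le v\le e,\\ R(v)/K(v)&\text{if }e<v\le u.\end{cases}
\]
This function is continuous and non-increasing, and
\begin{equation}\label{eq:shares}
\iint_{\CT}\Bigl(\int_{S^*}^u\phi\Bigr)=\int_2^uK\phi=\int_2^eI+\int_e^uR.
\end{equation}

Let $b=1.9$. To each pair we attach a weight $W(v)$, defined for $0<v\le u$. For a pure pair put
\[
W(v)=\min\Bigl\{\phi(v),\ s(v-S),\ \frac2\lambda s(v-t_\alpha)\Bigr\},
\]
and for a mixed pair put
\[
W(v)=\begin{cases}
s(v)/\lambda&\text{if }t_\beta\le v\le b,\\
\min\{\phi(v),\ s(v-t_\alpha)/\lambda\}&\text{if }v>\max(b,S),\\
0&\text{otherwise.}
\end{cases}
\]
Finally let
\[
L(v)=\iint_{\CT}W(v)\quad(v\le e),\qquad L(v)=\iint_{S^*\le v}W(v)\quad(e<v\le u).
\]

\subsection{Proof of (a)--(c)}
For $v>e$ every weight is at most $\phi(v)$. Hence $L(v)\le K(v)\phi(v)=R(v)$, which is (c).

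The labels add up to $1$ if there is exactly one non-zero label and it is $1$, or if there are exactly two and both are $2$. Hence, by \eqref{eq:palm} and Lemma \ref{le:s},
\begin{equation}\label{eq:p1}
p_1(v)\ge\int_{a(t_\alpha)=1}s(v-t_\alpha)\,d\alpha+\iint_{a(t_\alpha)=a(t_\beta)=2}s(v-S).
\end{equation}
The second term is at least the total weight of the pairs with both labels $2$. If $W(v)>0$, then $v\ge t_\beta$, and so $s(v)\le s(v-t_\alpha)\le s(v-t_\beta)$. Thus every other pair satisfies
\[
W(v)\le\frac1\lambda\sum_{\substack{t\in\{t_\alpha,t_\beta\}\\ a(t)=1}}s(v-t).
\]
The integral of the right side over $\CT$ is the first term in \eqref{eq:p1}. So $L\le p_1$, and by symmetry $L\le p_2$. This is (a).

Next, the pointwise inequality $1_{N=0}\ge1-N+1_{N=2}$ and Lemma \ref{le:s} give
\[
\PP(N_v=0)\ge1-F(v)+\iint_{\CT}s(v-S).
\]
The labels also add up to $0$ when the only non-zero labels are one $1$ and one $2$. Therefore
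\[
p_0(v)\ge1-F(v)+\iint_{\text{pure}}s(v-S)+2\iint_{\text{mixed}}s(v-S).
\]
Pure pairs have $W(v)\le s(v-S)$. If $b<v\le e$, mixed pairs have $W(v)\le2s(v-S)$, because $\lambda>1/2$. In this range we get
\[
p_0(v)-L(v)\ge1-F(v)\ge1-\log v\ge H(v).
\]
If $v\le b$, then $1-F(v)\ge s(v)$, and the mixed pairs have area at most $\lambda^2/4$. Hence
\[
p_0(v)-L(v)\ge\Bigl(1-\frac\lambda4\Bigr)s(v)\ge\Bigl(1-\frac\lambda4\Bigr)(1-\log b)=0.309\ldots>1-\log2.
\]
This proves (b).

\subsection{Proof of (d), assuming an estimate for one pair}
The extremal labelling vanishes on $(0,1]$. We measure the failure of this property by
\[
\xi_\alpha=(1-t_\alpha)_+,\qquad\Delta=\int_0^\lambda\xi_\alpha\,d\alpha.
\]
Note that $\xi_\alpha\in[0,1]$ is non-increasing in $\alpha$. For a pair write
\[
z=\min\{S^*,\max(S,e)\}.
\]

\begin{lemma}\label{le:pair}
Every pure or mixed pair satisfies
\[
\int_0^uW\ge\int_z^u\phi+0.09(\xi_\alpha+\xi_\beta)-\Bigl((e-S^*)_++\frac{0.08}{\lambda}\Bigr)\Delta.
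\]
\end{lemma}

A pair is omitted from $L(v)$ only when $e<v<S^*$. For such $v$ we have $W(v)\le\phi(v)$, and $W(v)=0$ if $v<S$. So the omission reduces the contribution of the pair to $\int_0^uL$ by at most $\int_z^{S^*}\phi$. We also have
\[
\iint_{\CT}(\xi_\alpha+\xi_\beta)=\lambda\Delta,\qquad\iint_{\CT}(e-S^*)_+=\int_2^eI\le0.023,
\]
the last bound being part of Lemma \ref{le:num} below. Integrating Lemma \ref{le:pair} over $\CT$, which has area $\lambda^2/2$, and using \eqref{eq:shares}, we get
\[
\int_0^uL\ge\int_2^eI+\int_e^uR+(0.09\lambda-0.023-0.04\lambda)\Delta.
\]
Since $0.05\lambda>0.027$, this proves (d).

\section{Auxiliary numerical estimates}\label{sec:num}

The following inequalities do not involve the labelling.

\begin{lemma}\label{le:num}
\textup{(i)} One has
\begin{gather*}
\int_e^u\phi\le0.39,\qquad\int_e^u(\phi-1+\lambda)_+\le0.08,\\
\int_e^u\Bigl(\phi(v)-\frac{\rho(v-1)}{\lambda}\Bigr)_+dv\le0.03.
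\end{gather*}

\textup{(ii)} If $e\le v\le u$ and $h\le\min(\phi(v),1-\lambda)$, then
\[
\rho(\max(c,v-1.6))\ge h\qquad\text{and}\qquad\rho(v-0.8)\ge\lambda h/2.
\]

\textup{(iii)} One has $\int_2^eI\le0.023$ and $\lambda^{-1}\int_b^u\rho\ge0.36$. For $1\le y\le c$ one has
\[
\frac1\lambda\int_y^b\rho\ge c-y+0.125.
\]
\end{lemma}

\begin{proof}
For $e\le v\le2c$ we have
\[
K(v)=I(v)-\int_c^{v-1}\frac{\log(v-t)}{t}\,dt,
\]
while $K(v)=\lambda^2/2$ for $v\ge2c$. Thus $R$, $K$ and $\rho(v-1)$ are given by one-dimensional integrals of elementary functions. The table lists their values rounded to four places, and the bounds that follow.
\[
\begin{array}{c|ccccccc}
v&e&2.8&2.9&3&3.2&3.5&u\\ \hline
R(v)&.0863&.0734&.0599&.0486&.0319&.0187&.0162\\
K(v)&.0863&.1011&.1158&.1271&.1413&.1465&.1465\\
\rho(v-1)&.4587&.4122&.3581&.3069&.2204&.1303&.0863\\ \hline
\phi(v)\le&1&.73&.52&.39&.23&.13&.12\\
\rho(v-1)/\lambda\ge&.84&.76&.66&.56&.40&.24&.15
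\end{array}
\]

(i) Between consecutive tabulated points, bound $\phi(v)$ by its value at the left end and $\rho(v-1)$ by its value at the right end. The three integrals are then at most
\begin{gather*}
0.082+0.073+0.052+0.078+0.069+0.029<0.39,\\
0.082\cdot0.542+0.1\cdot0.272+0.1\cdot0.062<0.08,\\
0.082\cdot0.24+0.1\cdot0.07<0.03.
\end{gather*}

(ii) If $v\le3.2$, then $v-1.6<c$ and $\rho(c)=1-\lambda\ge h$. Otherwise $h\le0.23$, while $\rho(u-1.6)\ge1-\log2.12>0.24$. This gives the first inequality. On the ranges $[e,3.2]$, $[3.2,3.5]$ and $[3.5,u]$, the quantity $\lambda h/2$ is at most $0.125$, $0.063$ and $0.036$ respectively. On the same ranges $\rho(v-0.8)$ is at least $\rho(2.5)>0.13$, $\rho(e)>0.086$ and $\rho(3)>0.048$. This gives the second.

(iii) We have $\int_2^eI=eR(e)-(c\lambda-c+1)=0.0226\ldots$. Next, $\int_c^b\rho=0.0740\ldots$ and $\rho(u)=0.0097\ldots$, so that
\[
\int_b^u\rho=e\rho(e)+u\rho(u)-\int_c^b\rho=0.196\ldots>0.36\lambda.
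\]
Finally, $\lambda^{-1}\int_y^b\rho-(c-y)$ is least when $\rho(y)=\lambda$, that is at $y=e/c$. There it equals $0.126\ldots$.
\end{proof}

\section{Proof of Lemma \ref{le:pair}}\label{sec:pair}

We first record that
\begin{equation}\label{eq:z}
t_\beta+\xi_\beta\le e^\beta,\qquad z\ge\min(S^*,e)\ge1+e^\beta,\qquad z\ge S+\xi_\alpha+\xi_\beta.
\end{equation}
The first two claims follow from \eqref{eq:quant} and $1\le e^\alpha\le e^\beta\le e-1$. If $t_\alpha\ge1$, the third says that $z\ge S$, which is clear. If $t_\alpha<1$, then $t_\alpha+\xi_\alpha=1$, and the third claim follows from the first two. In this last case we also have $S<e$, and so $z\le e$.

\subsection{Pure pairs}
For $0<h<1$ let $\tau=\tau(h)$ be the largest $v\le u$ with $\phi(v)\ge h$. Then $\tau\ge e$ and
\begin{equation}\label{eq:layer}
\int_z^u\phi=\int_0^1(\tau(h)-z)_+\,dh.
\end{equation}
Since $\phi$ and $s$ are non-increasing, we have $W\ge h$ on $[S,S+l]$ for any $l>0$ such that
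\begin{equation}\label{eq:cond}
l\le\tau-S,\qquad s(l)\ge h,\qquad s(l+t_\beta)\ge\lambda h/2.
\end{equation}

If $h\le1-\lambda$, take
\[
l(h)=(\tau-z)_++\tfrac15(\xi_\alpha+\xi_\beta).
\]
Suppose that $l(h)>0$. Then $z\le\tau$, since $\xi_\alpha+\xi_\beta>0$ implies $z\le e$. By \eqref{eq:z},
\[
l(h)\le\tau-S,\qquad l(h)\le\tau-1.6,\qquad l(h)+t_\beta\le\tau-0.8.
\]
So \eqref{eq:cond} follows from Lemma \ref{le:num}(ii) with $v=\tau$.

If $h>1-\lambda$, then $\tau\le3$, because $\phi(3)\le0.39<1-\lambda$. In this case take
\[
l(h)=(\tau-z)_+(1-\xi_{1-h}),
\]
and suppose again that $l(h)>0$. The first condition in \eqref{eq:cond} holds as $z\ge S$. Since $z\ge2$, we have $l(h)\le1-\xi_{1-h}\le t_{1-h}$, and so $s(l(h))\ge1-F(t_{1-h})=h$. Also $l(h)+t_\beta\le\tau-1\le2$ by \eqref{eq:z}, and $s(2)=1-\log2>\lambda/2$. So \eqref{eq:cond} holds here too.

It follows that $\int_0^uW\ge\int_0^1l(h)\,dh$. Using \eqref{eq:layer} and $(1-\lambda)/5>0.09$, we obtain
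\begin{equation}\label{eq:pure}
\int_0^uW\ge\int_z^u\phi+0.09(\xi_\alpha+\xi_\beta)-\int_0^\lambda(\tau(1-\theta)-z)_+\,\xi_\theta\,d\theta.
\end{equation}
By \eqref{eq:z} we have $(\tau-z)_+\le(e-S^*)_++(\tau-e)$. As functions of $\theta$, $\tau(1-\theta)$ is non-decreasing and $\xi_\theta$ is non-increasing. Chebyshev's integral inequality and Lemma \ref{le:num}(i) therefore give
\[
\begin{split}
\int_0^\lambda(\tau(1-\theta)-e)\xi_\theta\,d\theta
&\le\frac\Delta\lambda\int_{1-\lambda}^1(\tau(h)-e)\,dh\\
&=\frac\Delta\lambda\int_e^u(\phi-1+\lambda)_+\le\frac{0.08}{\lambda}\Delta.
\end{split}
\]
Together with \eqref{eq:pure}, this proves Lemma \ref{le:pair} for pure pairs.

\subsection{Mixed pairs}
Consider first the range $v\le b$. By \eqref{eq:quant},
\[
\begin{split}
\int_{t_\beta}^cs&=(1-\lambda)(c-t_\beta)+\int_\beta^\lambda(t_\theta-t_\beta)\,d\theta\\
&\ge(1-\lambda)(c-t_\beta)+t_\beta\int_\beta^\lambda(e^{\theta-\beta}-1)\,d\theta.
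\end{split}
\]
The last expression is linear in $t_\beta$. Its slope is at most
\[
-(1-\lambda)+(c-1-\lambda)=e-3<-\lambda/2,
\]
and at $t_\beta=e^\beta$ it equals $\int_{e^\beta}^c\rho$. Since $e^\beta-t_\beta\ge\xi_\beta$, Lemma \ref{le:num}(iii) gives
\begin{equation}\label{eq:early}
\int_0^bW\ge\frac1\lambda\int_{e^\beta}^b\rho+\frac{\xi_\beta}{2}\ge c-e^\beta+0.125+\frac{\xi_\beta}{2}.
\end{equation}

For the remaining range we claim that
\begin{equation}\label{eq:late}
\int_b^uW\ge\int_{\max(S,e)}^u\phi-0.03.
\end{equation}
Write $\widetilde\phi(v)=\min\{\phi(v),\rho(v-1)/\lambda\}$ for $e\le v\le u$. By Lemma \ref{le:num}(i) we have $\int_e^u(\phi-\widetilde\phi)\le0.03$. There are three cases.

If $S>e$, then $t_\alpha>1$. Hence $W\ge\widetilde\phi$ on $(S,u]$, and \eqref{eq:late} follows.

If $b<S\le e$, then for $e<v\le u$ the point $v'=v-e+S$ satisfies $S<v'\le v$ and $v'-t_\alpha=v-e+t_\beta\le v-1$. Hence $W(v')\ge\widetilde\phi(v)$, and \eqref{eq:late} follows again.

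If $S\le b$, note that $\rho/\lambda\le\phi$ on $[b,u]$. This holds on $[b,e]$ because $\rho(b)<\lambda$, and on $(e,u]$ because $\rho\le R$ and $K<\lambda$. Hence $W\ge\rho/\lambda$ on $(b,u]$. By parts (iii) and (i) of Lemma \ref{le:num},
\[
\int_b^uW\ge0.36\ge\int_e^u\phi-0.03.
\]
This proves \eqref{eq:late}.

If $z>e$, then $z=S$. If $z\le e$, then $S\le e$, and $e-z\le c-e^\beta$ by \eqref{eq:z}. In both cases
\[
\int_z^u\phi\le c-e^\beta+\int_{\max(S,e)}^u\phi.
\]
Adding \eqref{eq:early} and \eqref{eq:late}, we conclude that
\[
\int_0^uW\ge\int_z^u\phi+0.095+\frac{\xi_\beta}{2}\ge\int_z^u\phi+0.09(\xi_\alpha+\xi_\beta).
\]
This completes the proof of Lemma \ref{le:pair}. Proposition \ref{prop:L} now follows by Section \ref{sec:weights}, and Theorems \ref{th:cont} and \ref{th:main} follow by Section \ref{sec:red}.

\end{document}
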